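\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}^2}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\tb}{t_{\mathbf{b}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Decay for the Boltzmann Equation in Arbitrary Open Sets, and Instability in a Lipschitz Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Guo proved that small $L^\infty$ perturbations of a Maxwellian decay exponentially in smooth bounded domains. Two of his boundary conditions, in-flow and bounce-back, need no normal vector, and we ask in which open sets his theorem holds for them. For in-flow we give a necessary and sufficient condition on an arbitrary open set, bounded or not, and an explicit rate. Every open set of finite volume satisfies it. For bounce-back we prove the theorem in bounded connected open sets with few short chords, among them all $C^1$ domains. We then show that it is false in Lipschitz domains. For hard spheres there is a Lipschitz domain, smooth except at one point, in which the linearized flow decays in $L^2$ but grows exponentially in $L^\infty$, and the Maxwellian is nonlinearly unstable.
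\end{abstract}

\section{Introduction}

A dilute gas in a container $\Omega\subset\R^3$ is described by a density $F(t,x,v)\ge0$ which solves the Boltzmann equation
\begin{equation}\label{boltzmann}
\partial_tF+v\cdot\nabla_xF=Q(F,F).
\end{equation}
We consider hard potentials with angular cutoff:
\begin{align*}
Q(F_1,F_2)&=\int_{\R^3}\int_{\Sp}|v-u|^\gamma q_0(\sigma)\{F_1(u')F_2(v')-F_1(u)F_2(v)\}\,d\omega\,du\\
&\equiv Q_{\rm gain}(F_1,F_2)-\nu[F_1]F_2 .
\end{align*}
Here $v'=v-[(v-u)\cdot\omega]\omega$, $u'=u+v-v'$, $\sigma=\omega\cdot(v-u)/|v-u|$, $0\le\gamma\le1$, and $0\le q_0(\sigma)\le C|\sigma|$ with $\int q_0>0$. Hard spheres correspond to $\gamma=1$ and $q_0=|\sigma|$.

Guo [G] showed that the Maxwellian $\mu=e^{-|v|^2/2}$ is exponentially stable in a weighted $L^\infty$ norm for in-flow, bounce-back, specular and diffuse boundary conditions. His domains are bounded and smooth, and in the specular case also analytic and strictly convex. Much later work concerns the geometry. For specular reflection, Kim and Lee removed analyticity [KL1], and non-convex cylinders and tori were treated in [KL2] and [KKL]. For Maxwell's condition there are results in $C^1$ domains [BG] and in finite cylinders [Me], and a constructive $L^2$ theory [BCMT]. For in-flow in bounded domains, exponential decay was extended to soft potentials in [DD]. All these results assume some regularity of $\partial\Omega$.

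The in-flow and bounce-back conditions can be posed with no regularity at all, so it is natural to ask for the class of open sets in which Theorems 1 and 2 of [G] are true. We determine this class for in-flow. For bounce-back we show that it contains all bounded $C^1$ domains but not all bounded Lipschitz domains. The last fact may be unexpected, since the wall does no work on the gas and the $H$-theorem holds.

\subsection{Domain and Characteristics}

Let $\Omega$ be any nonempty open subset of $\R^3$. We write $\hat v=v/|v|$, and $|E|$ for the normalized measure of $E\subset\Sp$. The backward exit time is
\[
\tb(x,v)=\inf\{t\ge0:\ x-tv\notin\Omega\}\in[0,\infty],\qquad x\in\R^3 .
\]
The directions in which the complement is seen from $x$ within unit distance form the set $E(x)=\{\omega\in\Sp:\tb(x,\omega)\le1\}$. We say that $\Omega$ has \textbf{thick complement} if
\begin{equation}\label{thick}
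\inf_{y\in\R^3}\int_{B(y,R)}|E(x)|\,dx>0\quad\text{for some }R>0 .
\end{equation}
The decay rate will be expressed through the matrix $\mathbb V(x)=\frac1{4\pi}\int_{E(x)}\omega\otimes\omega\,d\omega$ and the number
\begin{equation}\label{Lambda}
\Lambda(\Omega)=\inf\Big\{\int_{\R^3}\big(|\nabla b|^2+\mathbb Vb\cdot b\big)dx:\ b\in H^1(\R^3;\R^3),\ \|b\|_{L^2}=1\Big\}\le1 .
\end{equation}
Condition (\ref{thick}) holds for every open set of finite volume, every open subset of a slab, and the complement of a periodic array of flat discs. Since $\mathbb V=I/3$ outside $\Omega$, Sobolev's inequality gives
\begin{equation}\label{faberkrahn}
\Lambda(\Omega)\ge c\,(1+|\Omega|)^{-2/3}.
\end{equation}

A \textbf{chord} is a component of the intersection of $\Omega$ with a line. The chord through $x\in\Omega$ with direction $\omega$ has length $\ell(x,\omega)=\tb(x,\omega)+\tb(x,-\omega)$. The proportion of short chords is measured by
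\begin{equation}\label{short}
\mathfrak s(\Omega)=\lim_{\delta\to0}\ \sup_{x\in\Omega}\big|\{\omega:\ell(x,\omega)<\delta\}\big|\in[0,1].
\end{equation}
If $\Omega$ is bounded and lies locally above graphs with Lipschitz constant $M$, the interior cone condition gives $\mathfrak s(\Omega)\le M/\sqrt{1+M^2}$. Thus $\mathfrak s<1$ for Lipschitz domains and $\mathfrak s=0$ for $C^1$ domains. Removing finitely many disjoint compact convex subsets of $\Omega$, such as polyhedra or flat plates, does not change $\mathfrak s$.

\subsection{Boundary Condition and Conservation Laws}

With $F=\mu+\sqrt\mu f$, equation (\ref{boltzmann}) becomes
\begin{equation}\label{pert}
\{\partial_t+v\cdot\nabla_x+L\}f=\Gamma(f,f),\qquad f(0)=f_0 ,
\end{equation}
where $\Gamma(f,g)=\mu^{-1/2}Q(\sqrt\mu f,\sqrt\mu g)$, $Lf=-\Gamma(\sqrt\mu,f)-\Gamma(f,\sqrt\mu)=\nu f-Kf$, and $\nu=\nu[\mu]$. The boundary conditions are imposed at the point $x$ where a particle with velocity $v$ enters a chord:
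\begin{align}
\text{in-flow:}\qquad&f(t,x,v)=g(t,x,v),\label{inflow}\\
\text{bounce-back:}\qquad&f(t,x,v)=f(t,x,-v).\label{bounceback}
\end{align}
Here $g$ is a Borel function on $[0,\infty)\times\partial\Omega\times\R^3$. For (\ref{bounceback}) we take $\Omega$ bounded. A particle then runs back and forth on its chord, which defines a measure preserving flow $\Phi_t(x,v)=(X(t;x,v),V(t;x,v))$. Mass and energy are conserved, and we normalize them by
\begin{equation}\label{cons}
\int_{\Omega\times\R^3}f_0\sqrt\mu\,dx\,dv=\int_{\Omega\times\R^3}|v|^2f_0\sqrt\mu\,dx\,dv=0 .
\end{equation}

\subsection{Main Results}

Fix a weight
\[
w(v)=(1+\rho|v|^2)^\beta e^{\theta|v|^2},\qquad \rho>0,\quad\beta\ge0,\quad0\le\theta<\tfrac14,\quad w^{-2}(1+|v|)^3\in L^1 ,
\]
and let $L^\infty_w$ be the space with norm $\|wf\|_\infty$. By a \emph{solution} we mean a function $f$, bounded in $L^\infty_w$ on bounded time intervals, which satisfies (\ref{pert}) in integrated form and the boundary condition along almost every trajectory. We denote by $U(t)$ the solution operator of $\{\partial_t+v\cdot\nabla_x+L\}f=0$, with $g=0$ in the in-flow case.

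\begin{theorem}\label{thminflow}
Let $\Omega\subset\R^3$ be an arbitrary nonempty open set, with the in-flow condition (\ref{inflow}).

(1) Assume (\ref{thick}). Then $\Lambda=\Lambda(\Omega)>0$, and there are $\delta,C>0$ with the following property. If $\lambda_0>0$, $\mu+\sqrt\mu f_0\ge0$, $\mu+\sqrt\mu g\ge0$ and
\[
\mathcal N\equiv\|wf_0\|_\infty+\sup_{t,x,v}e^{\lambda_0t}|wg|\le\delta,
\]
then there is a unique global solution with $F\ge0$, and
\[
\|wf(t)\|_\infty\le C\mathcal Ne^{-\lambda t},\qquad\lambda=\min\{\lambda_0,c_0\Lambda\}.
\]
The constant $c_0>0$ depends only on the collision kernel, while $\delta$ and $C$ depend only on the kernel, $w$ and $\Lambda$.

(2) Assume that (\ref{thick}) fails. Then for $g=0$ and $F_0=(1+\eps)\mu$ with any $\eps>0$, a solution with $F\ge0$ satisfies $\|wf(t)\|_\infty\ge\|wf_0\|_\infty$ for as long as it exists.
\end{theorem}

By (\ref{faberkrahn}), the rate for $g=0$ is at least $c(1+|\Omega|)^{-2/3}$, whatever the shape of $\Omega$.

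\begin{theorem}\label{thmbb}
There is $\mathfrak s_0\in(0,1)$, depending only on the collision kernel and $w$, with the following property. Let $\Omega$ be a bounded connected open set with $\mathfrak s(\Omega)<\mathfrak s_0$. Then there are $\delta,\lambda,C>0$ such that, if $\mu+\sqrt\mu f_0\ge0$, (\ref{cons}) holds and $\|wf_0\|_\infty\le\delta$, the bounce-back problem has a unique global solution with $F\ge0$, and
\[
\|wf(t)\|_\infty\le Ce^{-\lambda t}\|wf_0\|_\infty .
\]
\end{theorem}

This covers $C^1$ domains and domains with small Lipschitz constant. The smallness cannot be removed.

\begin{theorem}\label{thmunstable}
Consider hard spheres with the bounce-back condition. There is a bounded connected Lipschitz domain $\Omega$, whose boundary is $C^\infty$ except at one point, with the following properties.

(1) On data satisfying (\ref{cons}), $U(t)$ decays exponentially in $L^2$.

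(2) There is $\lambda_*>0$ such that the norm of $U(t)$ on $L^\infty_w$ is at least $e^{\lambda_*t}$ for all $t\ge0$.

(3) There is $\eps_0>0$ such that, for every $\delta>0$, some solution with $F\ge0$, (\ref{cons}) and $\|wf_0\|_\infty\le\delta$ reaches $\|wf(t)\|_\infty\ge\eps_0$ at a finite time.
\end{theorem}

We do not obtain a characterization for bounce-back as complete as Theorem \ref{thminflow}. For instance, we do not decide whether $L^\infty$ decay holds in every convex polyhedron.

\subsection{$L^2$ and $L^\infty$ Decay Theory}

The positive results follow the $L^2$--$L^\infty$ scheme of [G], whose iterated Duhamel formula goes back to Vidav [Vi]. Normal vectors and trace theorems are replaced by integration along chords. For in-flow, the energy identity bounds the increments of $f$ along free trajectories in the whole space. A Fourier transform turns this into a bound for the form (\ref{Lambda}) of the hydrodynamic fields. For bounce-back we use the contradiction argument of [G], and exclude concentration at the boundary by an estimate on long chords. Necessary and sufficient geometric conditions of a different kind, for linear Boltzmann equations with degenerate collisions, were obtained in [HL].

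\subsection{$L^\infty$ Growth}

The domain of Theorem \ref{thmunstable} has a flat floor carrying thin spikes of rapidly decreasing size. Suppose that $f\approx e^{\lambda t}g(v)$ near a point of the floor, and place a tiny spike there. On long chords $f$ hardly changes. On the short chords between the spike and the floor the particles are trapped, and $g$ is replaced by $(\lambda+\nu)^{-1}Kg$. A sequence of spikes therefore performs a Gauss--Seidel iteration for the operator $\lambda+L$, in which we may choose the order of the directions.

If mass were the only collision invariant and the kernel were positive, a maximum principle would prevent growth. Here there are two even invariants, mass and energy. For small imaginary $\lambda$, long iterations act on them through $2\times2$ matrices, and we show that some of these have an eigenvalue outside the unit circle. The phenomenon is akin to De Giorgi's unbounded solutions of elliptic systems [DG], and to the resonance for hyperbolic equations with oscillating coefficients found in [CDS].

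Section 2 collects tools. Sections 3 and 4 prove linear decay, Section 5 proves linear growth, and Section 6 treats the nonlinear problem.

\section{Preliminary}

We write $\|\cdot\|$ for $L^2$ norms and $\|f\|_\nu=\|\sqrt\nu f\|$. The following facts are classical; see [CIP, Chapter 7] and [G]. The frequency $\nu$ is radial and comparable to $(1+|v|)^\gamma$, and we put $\nu_0=\inf\nu$. The operator $K$ is compact and self-adjoint on $L^2(\R^3)$. If $\PP f=\{a+b\cdot v+c|v|^2\}\sqrt\mu$ denotes the orthogonal projection onto $\ker L$, then
\begin{equation}\label{classical}
(Lf,f)\ge C^{-1}\|f-\PP f\|_\nu^2,\qquad|w\Gamma(f,g)|\le C\nu\|wf\|_\infty\|wg\|_\infty .
\end{equation}
Let $k$ be the kernel of $K$ and $k_w(v,v')=k(v,v')w(v)/w(v')$. By [G, Lemma 7],
\[
|k(v,v')|\le\frac C{|v-v'|},\qquad\int|k_w(v,v')|e^{c|v-v'|^2}dv'\le\frac C{1+|v|},
\]
and the same holds with $w=1$. Treating large and bounded $v$ separately, we see that the family $\{k_w(v,\cdot)\}_v$ is bounded in $L^1$, uniformly integrable and tight, and that
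\begin{equation}\label{Kinterp}
\|wK\phi\|_{L^\infty_v}\le\eps\|w\phi\|_{L^\infty_v}+C_\eps\|\phi\|_{L^2_v}\qquad(\eps>0).
\end{equation}
A nonzero polynomial vanishes only on a null set. By compactness, for every $m>0$ we therefore have
\begin{equation}\label{poly}
\|\phi\|\le C_m\int_{\mathcal V}|\phi|\,dv\quad\text{if }\phi\in\ker L\text{ and }\mathcal V\subset\{|v|\le2\}\text{ has measure}\ge m .
\end{equation}

The damped transport semigroup is $G(t)\phi=e^{-\nu t}\mathbf 1_{t<\tb}\phi(x-tv,v)$ for in-flow and $G(t)\phi=e^{-\nu t}\phi\circ\Phi_{-t}$ for bounce-back. Iterating
\begin{equation}\label{duhamel}
U(t)=G(t)+\int_0^tG(s)KU(t-s)\,ds
\end{equation}
defines $U(t)$ on both $L^2$ and $L^\infty_w$, with norm at most $e^{Ct}$. For bounce-back, let $\PP_0$ be the orthogonal projection of $L^2(\Omega\times\R^3)$ onto $\EE=\operatorname{span}\{\sqrt\mu,|v|^2\sqrt\mu\}$. It is bounded on $L^\infty_w$, and $\PP_0U(t)=U(t)\PP_0=\PP_0$.

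\begin{lemma}\label{occupation}
For the bounce-back flow, $x\in\Omega$, $0<|s|\le N$ and $\psi\ge0$,
\[
\int_{|v|\le N,\ \ell(x,\hat v)\ge\delta}\psi(X(s;x,v))\,dv\le\frac{C_{N,\delta}}{|s|}\int_{\Omega\cap B(x,N^2)}\frac{\psi(y)}{|x-y|^2}\,dy .
\]
For $X=x+sv$ and $\psi$ supported in $\Omega$, the same holds with no restriction on $\ell$.
\end{lemma}

\begin{proof}
We have $X(s;x,r\omega)=X(rs;x,\omega)$. In time $N^2$, a particle of unit speed passes each point of its chord at most $2+N^2/\delta$ times. So $\int_0^N\psi(X(rs;x,\omega))r^2dr$ is at most $C_{N,\delta}/|s|$ times the integral of $\psi$ over the part of the chord in $B(x,N^2)$. Now integrate in $\omega$.
\end{proof}

For hard spheres, $\nu$ is strictly increasing in $|v|$, and with $d=|v-v'|$,
\begin{equation}\label{hs}
k(v,v')=\frac{8\pi}d\exp\Big(-\frac{d^2}8-\frac{(|v|^2-|v'|^2)^2}{8d^2}\Big)-2\pi d\,e^{-(|v|^2+|v'|^2)/4}.
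\end{equation}
Put $|\phi|_\omega^2=\int_0^\infty|\phi(s\omega)|^2\nu(s)s^2ds$, so that $\|\phi\|_\nu^2=\int_{\Sp}|\phi|_\omega^2d\omega$.

\begin{lemma}\label{angular}
Consider hard spheres, and let $\omega,\omega'\in\Sp$ make the angle $\vartheta\in(0,\pi]$. Then
\begin{equation}\label{logbound}
\int_0^\infty|k(s\omega,t\omega')|\,t^2dt\le C\nu(s)\log(4/\vartheta).
\end{equation}
For $s>0$ and bounded continuous $\phi$,
\begin{equation}\label{loglimit}
\lim_{\vartheta\to0}\frac1{\log(1/\vartheta)}\int_0^\infty k(s\omega,t\omega')\phi(t)\,t^2dt=16\pi s^2e^{-s^2/2}\phi(s).
\end{equation}
If $\phi(v)=0$ for $\hat v\notin E$, then
\begin{equation}\label{smallset}
\sup_\omega|\nu^{-1}K\phi|_\omega^2\le C|E|^{2/3}\|\phi\|_\nu^2 .
\end{equation}
\end{lemma}

\begin{proof}
Here $d^2=(s-t)^2+4st\sin^2(\vartheta/2)$, so $d$ is comparable to $|s-t|+\vartheta(s+t)$. Hence $(s^2-t^2)^2/d^2\ge c\min\{(s+t)^2,(s-t)^2/\vartheta^2\}$, and
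\[
|k|\le C\frac{e^{-c(s+t)^2}}{|s-t|+\vartheta t}+\frac C{\vartheta t}\,e^{-c(s-t)^2/\vartheta^2}.
\]
The two terms contribute at most $C\log(4/\vartheta)$ and $C(1+s)$ to (\ref{logbound}).

For (\ref{loglimit}), fix $s$ and a small $\eps$. The second term of (\ref{hs}) and the regions $|t-s|\le\vartheta/\eps$ and $|t-s|\ge\eps$ contribute amounts that stay bounded as $\vartheta\to0$. In the remaining region, the first term of (\ref{hs}) equals $8\pi|t-s|^{-1}e^{-s^2/2}(1+O(\eps))$. This gives the limit.

By (\ref{logbound}), the symmetry of $k$ and Schur's test in the radial variable, $|\nu^{-1}K\phi|_\omega\le C\int_E\log(4/\vartheta)|\phi|_{\omega'}d\omega'$. Since $\int_E\log^2(4/\vartheta)d\omega'\le C|E|^{2/3}$, we obtain (\ref{smallset}).
\end{proof}

\section{$L^2$ Decay Theory}

\subsection{In-flow Boundary Condition}

\begin{proposition}\label{L2inflow}
For every open set, $\|U(t)f_0\|\le e^{1-4c_0\Lambda t}\|f_0\|$, where $c_0\in(0,\nu_0/4]$ depends only on the collision kernel. If (\ref{thick}) holds, then $\Lambda>0$.
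\end{proposition}

\begin{proof}
Let $\|f_0\|=1$ and $T>0$, and extend $f=U(t)f_0$ by zero outside $[0,T]\times\Omega$. A free trajectory $t\mapsto(x+tv,v)$ lies in $\Omega$ during countably many time intervals. On each of them $\frac d{dt}f=-Lf$, and $f$ vanishes at every time of entry. For a time interval $I$, let $\mathcal B(I)$ be the integral over $(x,v)\in\R^6$ of the sum of the values of $|f|^2$ at the times of exit in $I$. Summing over the intervals and integrating over the trajectories gives
\[
\|f(t)\|^2+2\int_0^t(Lf,f)\,ds+\mathcal B([0,t])=1 .
\]
By (\ref{classical}), both $f-\PP f$ and
\[
J(t,x,v)=\mathbf 1_{|v|\le2}\int_0^1|Lf|(t+s,x+sv,v)\,ds
\]
have norm at most $C$ in $L^2(\R\times\R^3\times\R^3)$.

\textbf{Step 1. Increments.} Let $|v|\le2$, $0\le s\le1$ and $0\le t\le T-s$. The difference $f(t+s,x+sv,v)-f(t,x,v)$ is bounded by $J(t,x,v)$ if the segment $[x,x+sv]$ lies in $\Omega$. Otherwise the first term is bounded by $J$, and the second by $J$ plus the value of $|f|$ at the next exit. Since $\int\mathcal B([t,t+1])dt\le1$ and $\|f(t)\|\le1$, we get
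\[
\int_\R\int_{\R^3}\int_{|v|\le2}|f(t+s,x+sv,v)-f(t,x,v)|^2dv\,dx\,dt\le C .
\]
The same bound then holds for $\PP f$. Take the Fourier transform in $(t,x)$ and integrate over $s\in[0,1]$:
\[
\iint\int_{|v|\le2}\min\{1,|\tau+v\cdot\xi|^2\}\,|\widehat{\PP f}|^2dv\,d\xi\,d\tau\le C .
\]
The set $\{|v|\le2:|\tau+v\cdot\xi|\ge|\xi|\}$ has measure bounded below. By (\ref{poly}), the coefficients of $\PP f$ satisfy
\begin{equation}\label{gradient}
\iint\min\{1,|\xi|^2\}\big(|\hat a|^2+|\hat b|^2+|\hat c|^2\big)d\xi\,d\tau\le C .
\end{equation}

\textbf{Step 2. Absorption.} If $t\ge1$, $1\le|v|\le2$ and $\hat v\in E(x)$, then $|f(t,x,v)|\le J(t-1,x-v,v)$. So $f$, and hence $\PP f$, has $L^2$ norm at most $C$ on $\{1\le|v|\le2,\ \hat v\in E(x)\}$. The functions $1,|v|,|v|^2$ are independent on each ray, and therefore
\begin{equation}\label{potential}
\iint\big\{|E(x)|(|a|^2+|c|^2)+\mathbb Vb\cdot b\big\}dx\,dt\le C .
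\end{equation}

\textbf{Step 3. Decay.} Split $b$ into its parts with $|\xi|\le1$ and $|\xi|>1$. The second is bounded in $L^2$ by (\ref{gradient}). To the first we apply (\ref{Lambda}), (\ref{gradient}), (\ref{potential}) and $0\le\mathbb V\le I$. This gives $\Lambda\iint|b|^2\le C$. As $\mathbb V\le|E(x)|I$, the same argument applies to $(a,0,0)$ and $(c,0,0)$. Hence
\[
\Lambda T\|f(T)\|^2\le\Lambda\int_0^T\|f\|^2dt\le C .
\]
If $\Lambda>0$, then $\|U(T)\|\le1/e$ for $T=Ce^2/\Lambda$, and the decay follows by iteration.

Finally assume (\ref{thick}), and let $B=B(y,R)$. For a unit vector $e$, the set $\{|\omega\cdot e|<\eps\}$ has measure $\eps$. So $\int_B\mathbb V\,dx\ge C^{-1}I$ uniformly in $y$. Poincar\'e's inequality then gives $\int_B|b|^2\le C\int_B(|\nabla b|^2+\mathbb Vb\cdot b)$. Integrating in $y$ shows that $\Lambda>0$.
\end{proof}

\subsection{Bounce-Back Reflection}

\begin{proposition}\label{L2bb}
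Let $\Omega$ be bounded and connected with $\mathfrak s(\Omega)<1$. Then $U(t)-\PP_0$ decays exponentially in the operator norm of $L^2$.
\end{proposition}

\begin{proof}
Integration along trajectories gives $\|f(t)\|^2+2\int_0^t(Lf,f)ds=\|f_0\|^2$. It suffices to show that $U(1)$ has norm less than one on $\ker\PP_0$. If not, there are solutions $f_j$ with $\PP_0f_j(0)=0$, $\|f_j(0)\|=1$ and $\|f_j(1)\|\to1$. Then
\begin{equation}\label{contradiction}
\int_0^1\|f_j-\PP f_j\|_\nu^2dt\to0,\qquad\int_0^1\|\PP f_j\|^2dt\to1 .
\end{equation}
We may assume that $f_j(0)$ converges weakly. Then $f_j$ converges weakly to a solution $f$ with $\PP_0f=0$. By the averaging lemma [GLPS], the convergence is strong on compact subsets of $(0,1)\times\Omega$.

\textbf{No boundary concentration.} Choose $\delta$ so that the sets $\mathcal V(x)=\{|v|\le2:\ell(x,\hat v)\ge\delta\}$ have measure bounded below, and put
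\[
A\phi(t,x)=\int_{\mathcal V(x)}\phi(\Phi_{-t}(x,v))\,dv,\qquad0<t<1 .
\]
On $\{|v|\le2\}$ we have $Lf_j\to0$, so $f_j-f_j(0)\circ\Phi_{-t}\to0$ in $L^2$. By (\ref{poly}), $\|\PP f_j(t,x)\|_{L^2_v}\le CA|f_j(0)|(t,x)$, up to an error which tends to zero in $L^2_{t,x}$. The condition $v\in\mathcal V(x)$ is invariant under the flow, so
\[
AA^*\psi(t,x)=\int_0^1\int_{\mathcal V(x)}\psi(s,X(s-t;x,v))\,dv\,ds .
\]
For $D\subset\Omega$, Schur's test and Lemma \ref{occupation} give
\[
\|\mathbf 1_DA\|^2=\|\mathbf 1_DAA^*\mathbf 1_D\|\le C\int_0^1\min\{1,|D|^{1/3}/s\}\,ds ,
\]
which tends to zero with the volume $|D|$. Take for $D$ the complement in $\Omega$ of a large compact subset. Since also $\|f_j(t)\|\le1$, we conclude that $f_j\to f$ strongly on $(0,1)\times\Omega$. By (\ref{contradiction}), $f=\PP f\ne0$.

\textbf{The limit vanishes.} The equation $\{\partial_t+v\cdot\nabla_x\}f=0$ reads
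\[
\nabla c=0,\qquad2\partial_tc\,\delta_{il}+\partial_ib_l+\partial_lb_i=0,\qquad\partial_tb+\nabla a=0,\qquad\partial_ta=0 .
\]
As $\Omega$ is connected, $c=c(t)$, the field $b+c'(t)x$ is a rigid motion, and $\partial_t^2b=0$. So $a,b,c$ are polynomials, as in [G, Lemma 12]. Along a chord with direction $\omega$, the function $b\cdot\omega$ has derivative $-c'(t)$. By (\ref{bounceback}) it vanishes at both ends of almost every chord. Thus $c'=0$, $b=0$, and $a$ is constant. Then $f=\PP_0f=0$, a contradiction.
\end{proof}

\section{$L^\infty$ Decay Theory}

By uniform integrability and tightness, we can fix $\mathfrak s_0\in(0,1)$ so that
\begin{equation}\label{s0}
\sup_v\int_{\hat v'\in E}|k_w(v,v')|\,dv'\le\frac{\nu_0}8\quad\text{whenever }|E|\le\mathfrak s_0 .
\end{equation}

\begin{lemma}\label{bootstrap}
Consider in-flow in any open set, or bounce-back with $\mathfrak s(\Omega)<\mathfrak s_0$. Let $f=U(t)f_0$, $0\le\lambda\le\nu_0/2$, $T>0$, and
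\[
M=\sup_{t\le T}e^{\lambda t}\|wf(t)\|_\infty,\qquad M_2=\sup_{t\le T}\,\sup_{x_0}e^{\lambda t}\|\mathbf 1_{B(x_0,1)}f(t)\| .
\]
Then $M\le C\{\|wf_0\|_\infty+M_2\}$. The constant is independent of $T$, and for in-flow also of $\Omega$.
\end{lemma}

\begin{proof}
Let $q=e^{\lambda t}w|Kf|$, extended by zero outside $\Omega$, and $m=\sup_{t\le T}\|q(t)\|_\infty$. By (\ref{duhamel}), $M\le\|wf_0\|_\infty+2m/\nu_0$ and
\[
q(t,x,v)\le C\|wf_0\|_\infty+\int_0^te^{-\nu_0s/2}\int|k_w(v,v')|\,q(t-s,\Phi_{-s}(x,v'))\,dv'ds .
\]
For in-flow, $\Phi$ denotes free flight.

For bounce-back, fix $\delta$ with $|\{\omega:\ell(x,\omega)<\delta\}|\le\mathfrak s_0$ for all $x$. By (\ref{s0}), the velocities $v'$ on such short chords contribute at most $m/4$. In both cases, for a fixed large $N$, the region where $|v'|>N$, or $|k_w|>N$, or $s\notin[1/N,N]$ contributes at most $m/4$.

On the remaining region we use (\ref{Kinterp}) and Lemma \ref{occupation}. Its contribution is at most
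\[
C_N\eps M+C_{N,\eps}\sup_{s\le T}e^{\lambda s}\int_{\Omega\cap B(x,N^2)}\frac{\|f(s,y)\|_{L^2_v}}{|x-y|^2}\,dy\le C_N\eps M+C_{N,\eps}(rM+C_{N,r}M_2),
\]
where we split the integral at $|x-y|=r$. Choose first $\eps$ and then $r$ small.
\end{proof}

\begin{proposition}\label{Linfty}
(1) For in-flow with $\Lambda>0$, $\|wU(t)f_0\|_\infty\le Ce^{-2c_0\Lambda t}\|wf_0\|_\infty$, where $C$ depends only on the kernel, $w$ and $\Lambda$.

(2) For bounce-back in a bounded connected open set with $\mathfrak s(\Omega)<\mathfrak s_0$, $U(t)-\PP_0$ decays exponentially in the operator norm of $L^\infty_w$.
\end{proposition}

\begin{proof}
Part (2) follows from Lemma \ref{bootstrap} and Proposition \ref{L2bb}, since $L^\infty_w\subset L^2$.

In part (1), $f_0$ need not lie in $L^2$, so we localize. Let $\lambda=2c_0\Lambda$, $\kappa=\lambda/(2eN)$ with $N$ large, and $\psi=e^{-\kappa|x-x_0|}$. Then $\psi f$ solves the linear problem with the source $(v\cdot\nabla\psi)f$. We split this source at $|v|=N$ and use $\|\psi\|=C\kappa^{-3/2}$. By Proposition \ref{L2inflow}, the quantity $M_\psi=\sup_{t\le T}e^{\lambda t}\|\psi f(t)\|$ satisfies
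\[
M_\psi\le e\|\psi f_0\|+\frac e\lambda\Big\{\kappa NM_\psi+C\kappa^{-1/2}M\Big(\int_{|v|>N}|v|^2w^{-2}dv\Big)^{1/2}\Big\}.
\]
We have $e\kappa N/\lambda=1/2$. Also $N\int_{|v|>N}|v|^2w^{-2}dv\to0$, because $|v|^3w^{-2}\in L^1$. Taking the supremum over $x_0$ gives $M_2\le C_N\|wf_0\|_\infty+o(1)M$ as $N\to\infty$. Lemma \ref{bootstrap} completes the proof.
\end{proof}

\section{$L^\infty$ Growth in a Lipschitz Domain}

In this section we consider hard spheres with bounce-back reflection, and functions are complex valued. Let $H$ be the Hilbert space of even functions of $v$ with norm $\|\cdot\|_\nu$, and put
\[
B_\lambda=(\lambda+\nu)^{-1}K,\qquad N_\lambda=I-B_\lambda .
\]
The operator $B_\lambda$ is compact on $H$. The operator $N=N_0=\nu^{-1}L$ is self-adjoint and nonnegative on $H$, with kernel $\EE$. Hence $e^{-nN}$ converges in norm, as $n\to\infty$, to the orthogonal projection $P$ of $H$ onto $\EE$.

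A line which is neither horizontal nor vertical is parallel to a unique vector $(e_\alpha,z)$, with $e_\alpha=(\cos\alpha,\sin\alpha)$ and $z>0$. Bounded functions of $(\alpha,z)$ thus act on $H$ by multiplication.

\subsection{An Unstable Iteration}

A \emph{rate} is a positive multiple of the indicator of a set $\{\alpha\in I,\ z<z_1\}$, where $I$ is an arc or the whole circle and $0<z_1\le\infty$. A \emph{word} is a finite product
\begin{equation}\label{word}
W_\lambda=e^{-p_lN_\lambda}\cdots e^{-p_1N_\lambda}
\end{equation}
with rates $p_j$. Expanding the exponentials, we write it as $W_\lambda=I-X_\lambda N_\lambda$.

\begin{proposition}\label{unstableword}
There are a word and a number $\lambda$ with $\re\lambda>0$ such that $W_\lambda$ has an isolated eigenvalue of modulus greater than one.
\end{proposition}

\begin{proof}
\textbf{Step 1. Reduction to $\EE$.} Let $Y=P\nu^{-1}|_\EE$. It is self-adjoint and positive definite. It is not a multiple $\kappa I$ of the identity. Otherwise $\int(1-\kappa\nu)(|v|^2-s_0^2)\mu\,dv$ would vanish for every $s_0$, which is impossible because $\nu$ is strictly increasing. So $Y$ has two distinct real eigenvalues.

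Given a word $W_\lambda$, possibly empty, consider the word
\[
T_\lambda=e^{-nN_\lambda}W_\lambda=I-\tilde X_\lambda N_\lambda,\qquad\tilde X_\lambda=\int_0^ne^{-sN_\lambda}ds+e^{-nN_\lambda}X_\lambda .
\]
Both $W_0$ and $T_0$ are the identity on $\EE$. As $n\to\infty$, $T_0$ converges in norm to $PW_0$, which is a projection onto $\EE$. So for large $n$ the eigenvalue $1$ of $T_0$ has a spectral projection $P_n$ with range $\EE$, the rest of the spectrum lies in the disc of radius $1/2$, and $P_n\to PW_0$.

Fix such an $n$. By analytic perturbation theory [Ka, Chapter VII], the part of $T_\lambda$ with spectrum near $1$ is conjugate, by an operator $I+O(\lambda)$, to $I-\lambda Z+O(\lambda^2)$ on $\EE$. Here $Z=-P_n\partial_\lambda T_\lambda|_{\lambda=0}$, restricted to $\EE$, is a real $2\times2$ matrix. Therefore
\begin{equation}\label{slow}
\lim_{\xi\downarrow0}(T_{i\xi})^{[t/\xi]}=e^{-itZ}P_n\quad\text{in norm, for }t>0 .
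\end{equation}

To compute $Z$, let $u\in\EE$. Then $\partial_\lambda N_\lambda u|_{\lambda=0}=\nu^{-1}u=Yu+N\psi$ for some $\psi\in H$. Since $Nu=0$ and $P_n\tilde X_0N=P_n(I-T_0)=0$, we find $Z=P_n\tilde X_0Y=nY+P_ne^{-nN}X_0Y$. Hence
\[
Z-nY\to PX_0Y\qquad(n\to\infty).
\]
Let $\mathcal S$ be the real span of all the matrices $Z$. It contains $Y$, which comes from the empty word, and so it contains every $PX_0Y$. Replace $p_j$ by $t_jp_j$ and take the Taylor coefficient of $t_1\cdots t_l$. This gives
\begin{equation}\label{chain}
Pp_lNp_{l-1}N\cdots Np_1Y\in\mathcal S .
\end{equation}
By multilinearity, (\ref{chain}) also holds when the $p_j$ are indicators of rectangles in $(\alpha,z)$.

\textbf{Step 2. $\mathcal S$ contains all real matrices.} Suppose not, and let $u_0=\sqrt\mu$, $u_1=|v|^2\sqrt\mu$. As $Y$ is invertible, there is a nonzero real matrix $(c_{ij})$ such that
\[
\sum_{i,j=0}^1c_{ij}\,(p_lN\cdots Np_1u_j,u_i)_H=0
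\]
for all $l\ge1$ and all rectangles. Shrink the rectangles to lines, of which consecutive ones make prescribed angles $\vartheta_1,\dots,\vartheta_{l-1}\in(0,\pi/2]$. For small rectangles $p_{j+1}Np_j=-p_{j+1}B_0p_j$. Dividing by their measures and passing to the limit, we get
\begin{equation}\label{radial}
\sum c_{ij}\int_0^\infty\big(\mathcal K_{\vartheta_{l-1}}\cdots\mathcal K_{\vartheta_1}u_j\big)u_i\,\nu s^2ds=0,
\end{equation}
where, for $\omega\cdot\omega'=\cos\vartheta$,
\[
\mathcal K_\vartheta\phi(s)=\frac1{\nu(s)}\int_0^\infty\{k(s\omega,t\omega')+k(s\omega,-t\omega')\}\phi(t)\,t^2dt .
\]
The passage to the limit is justified by dominated convergence, since $|k(s\omega,\pm t\omega')|\le C(s+t)^{-1}e^{-c(s+t)^2}$ when $\vartheta$ is bounded below.

By Lemma \ref{angular}, for bounded continuous $\phi$ the functions $\mathcal K_\vartheta\phi/\log(1/\vartheta)$ converge boundedly and pointwise, as $\vartheta\to0$, to $m\phi$, where
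\[
m(s)=16\pi s^2e^{-s^2/2}/\nu(s).
\]
In (\ref{radial}) let $\vartheta_1\to0$, then $\vartheta_2\to0$, and so on. We either do this for all the angles, or keep the last one equal to $\pi/2$. Using the symmetry of $k$, we obtain $\int_0^\infty m^n\Psi s^2ds=0$ for all $n\ge0$, for both of the bounded functions
\[
\Psi_1=\nu\sum c_{ij}u_ju_i,\qquad\Psi_2=\nu\sum c_{ij}u_j\mathcal K_{\pi/2}u_i .
\]
As $m$ is bounded, the Weierstrass theorem shows that the image of the measure $\Psi s^2ds$ under $m$ vanishes. In particular
\begin{equation}\label{level}
\int_{\{m<\eps\}}\Psi s^2ds=0\quad\text{for all }\eps>0 .
\end{equation}

We claim that neither $\Psi$ nor $-\Psi$ can be bounded below by a positive multiple of $e^{-s^2/2}$ for large $s$. Indeed, let $\eps=C_1Re^{-R^2/2}$, with $R$ large and $C_1$ chosen so that $m<\eps$ on $[R,\infty)$. The set $\{m<\eps\}$ consists of a part within $[0,C\sqrt\eps]$ and a part where $s$ is large. The first contributes $O(\eps^{3/2})$ to (\ref{level}). Under such a lower bound, the second would contribute at least $c\int_R^\infty s^2e^{-s^2/2}ds\ge c'\eps$ in modulus. This contradicts (\ref{level}).

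Now $\Psi_1=\nu e^{-s^2/2}\{c_{00}+(c_{01}+c_{10})s^2+c_{11}s^4\}$, so the claim forces $(c_{ij})$ to be antisymmetric. Then $c_{01}\ne0$, and (\ref{hs}) with $d^2=s^2+t^2$ gives
\[
\Psi_2(s)=4\pi c_{01}e^{-s^2/2}\int_0^\infty\Big\{\frac4de^{-t^4/(2d^2)}-d\,e^{-t^2/2}\Big\}(s^2-t^2)\,t^2dt .
\]
Since $t^4/d^2\ge\frac12\min\{t^4/s^2,t^2\}$ and $|s^2-t^2|/d\le s+t$, the first term contributes $O(s^{5/2})$ to the integral as $s\to\infty$. The second contributes $-s^3(\sqrt{\pi/2}+o(1))$. This contradicts the claim, and Step 2 is complete.

\textbf{Step 3. Growth.} Let $\mathfrak G$ be the closed semigroup generated by the scalars of modulus one and all the matrices $e^{-itZ}$, $t\ge0$. By the Lie product formula it contains $e^{-it(Y+\eps Z)}$ for $t,\eps\ge0$. For small $\eps$, the matrix $Y+\eps Z$ has distinct real eigenvalues. Its exponential is then periodic in $t$ up to scalars of modulus one, and so belongs to $\mathfrak G$ for negative $t$ as well. These matrices span $\mathcal S$. By the product formula again, $e^{-iA}\in\mathfrak G$ for every real matrix $A$.

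Taking $A$ with eigenvalues $\pm i$, we see that some finite product $\prod_je^{-it_jZ_j}$ with $t_j>0$ has an eigenvalue of modulus greater than one. By (\ref{slow}), the corresponding words $\prod_j(T^{(j)}_{i\xi})^{[t_j/\xi]}$ converge in norm to an operator of rank two which acts on $\EE$ as this product. Isolated eigenvalues of finite multiplicity persist under small perturbations. So we may fix a small $\xi$, and then move $\lambda=i\xi$ slightly to the right.
\end{proof}

We fix this $\lambda$ for the rest of the section. Since $L\ge0$ and $L\ge\nu-\|K\|$,
\begin{equation}\label{coercive}
\re((\lambda+L)\phi,\phi)\ge c\|\phi\|_\nu^2 .
\end{equation}

\subsection{A Single Spike}

Write $x=(x',x_3)$ and identify the floor $\{x_3=0\}$ with $\R^2$. Let $\varphi\in C_c^\infty(\R^2)$ be radial, strictly decreasing from $1$ to $0$ as $|x'|$ goes from $0$ to $1$, and zero for $|x'|\ge1$. The \emph{spike} of width $\eta$ and the region above it are
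\[
\mathcal O=\{|x'|\le\eta,\ 0\le x_3\le\varphi(x'/\eta)\},\qquad D=\{x_3>\varphi(x'/\eta)\}.
\]
Let $\chi(x,v)=1$ if the chord of $D$ through $x$ parallel to $v$ is bounded, and $\chi(x,v)=0$ otherwise. For $v_3\ne0$, $\chi=1$ means that the upward ray from $x$ hits the spike. Let $\mathbf A$ be the orthogonal projection in $L^2(D;H)$ which averages over each bounded chord and gives zero on unbounded chords.

Fix a continuous probability density $\varrho$ on the floor, with compact support in $\R^2\setminus\{0\}$. For $g\in H$ define
\begin{equation}\label{cell}
h=-\chi N_\lambda g,\qquad e=\mathbf AB_\lambda(h+e),\qquad\mathcal Tg=\int_{\R^2}\varrho(y)\{g+h(y)+e(y)\}\,dy .
\end{equation}
Both $h$ and $e$ are constant on chords, which gives a meaning to their values on the floor. Let $\mathsf d(r)$ be the diameter of $\{\varphi\ge r\}$ for $r>0$. It is continuous, with $\mathsf d(0+)=2$ and $\mathsf d=0$ on $[1,\infty)$.

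\begin{lemma}\label{spike}
The equation for $e$ has a unique solution in $L^2(D;H)$. As $\eta\to0$,
\[
\mathcal T=I-\eta\,pN_\lambda+o(\eta)\quad\text{in operator norm},\qquad p(\alpha,z)=\int_0^\infty\varrho(-te_\alpha)\,\mathsf d(tz)\,dt .
\]
\end{lemma}

\begin{proof}
Let $\|g\|_\nu=1$. For fixed $x$, the directions with $\chi=1$ have measure at most $C\eta/\{|x'|(1+|x'|)\}$. For a fixed direction $(\alpha,z)$, the points with $\chi=1$ lie in $\{0<x_3<1,\ |x'\cdot e_\alpha^\perp|\le\eta\}$. By (\ref{smallset}) and Fubini's theorem,
\[
\int_D\sup_\omega|B_\lambda h(x)|_\omega^2dx\le C\eta\int_\R\Big(\frac\eta{|t|(1+|t|)}\Big)^{2/3}dt\le C\eta^{5/3}.
\]
The equation for $e$ says that $e=\mathbf Ae$ and $\mathbf A(\lambda+L)e=\mathbf AKh$. By (\ref{coercive}) and the Lax--Milgram lemma it has a unique solution, and $\|e\|_\nu\le C\eta^{5/6}$. Put $\mathsf k(x)=\sup_\omega|B_\lambda(h+e)(x)|_\omega$, extended by zero outside $D$. Using (\ref{smallset}) with $E=\Sp$, we get $\|\mathsf k\|_{L^2}\le C\eta^{5/6}$.

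Let $y\in\operatorname{supp}\varrho$, and let $\omega$ be parallel to $(e_\alpha,z)$. If the chord from $y$ in this direction is bounded, then $|y\cdot e_\alpha^\perp|\le\eta$ and its horizontal length lies between $1/C$ and $C$. So $|e(y)|_\omega\le C\int_0^C\mathsf k(y+te_\alpha,tz)dt$ on a set of $y$ of area at most $C\eta$, and $|e(y)|_\omega=0$ elsewhere. By the Cauchy--Schwarz inequality in $y$,
\[
\Big|\int\varrho(y)e(y)\,dy\Big|_\omega\le\frac{C\eta^{1/2}}z\int_0^{Cz}\|\mathsf k(\cdot,x_3)\|_{L^2(\R^2)}dx_3 .
\]
Since $d\omega\le d\alpha\,dz$, Hardy's inequality gives $\|\int\varrho e\,dy\|_\nu\le C\eta^{1/2}\|\mathsf k\|_{L^2}\le C\eta^{4/3}$.

Finally write $y=-te_\alpha+re_\alpha^\perp$. The ray from $y$ hits the spike if $t>0$ and $2|r|<\eta\,\mathsf d(tz)$. It does so only if $t>0$ and $2|r|\le\eta\,\mathsf d((t-\eta)z)$. Hence $\int\varrho(y)\chi(y,\cdot)dy=\eta p+o(\eta)$, uniformly in $(\alpha,z)$.
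\end{proof}

\begin{lemma}\label{finitelymany}
There are finitely many spikes $\mathcal O_j$ and densities $\varrho_j$, with operators $\mathcal T_j$, $1\le j\le J$, a nonzero bounded linear functional $\mathsf f$ on $H$, and a number $\zeta$ with $|\zeta|>1$, such that $\mathsf f\circ\mathcal T_J\cdots\mathcal T_1=\zeta\mathsf f$.
\end{lemma}

\begin{proof}
Every rate is a bounded almost everywhere limit of positive multiples of the functions $p$ of Lemma \ref{spike}. To see this, let $\mathsf d$ approach $2\cdot\mathbf 1_{[0,1)}$, and take $\varrho(-te_\alpha)$ to be the product of an approximation of $\mathbf 1_I(\alpha)$ and a function concentrated near $t=1/z_1$. For $z_1=\infty$ let this point tend to zero.

The word of Proposition \ref{unstableword} has the form $W=M+C_W$, where $M=e^{-\sum p_j}$ and $C_W$ is compact. Let $W_n=M_n+C_n$ be obtained from it by such approximations. Then $0\le M_n\le1$ and $M_n\to M$ almost everywhere. Moreover $C_n\to C_W$ in norm, because every term of its power series contains the compact factor $B_\lambda$. So
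\[
I-(\zeta-M_n)^{-1}C_n\to I-(\zeta-M)^{-1}C_W
\]
in norm, locally uniformly in $|\zeta|>1$. The inverses are uniformly bounded on a small circle around the unstable eigenvalue of $W$. If infinitely many $W_n$ had no spectrum inside this circle, the maximum principle would bound their inverses inside it as well, which is impossible. So some $W_n$ has an isolated eigenvalue of finite multiplicity outside the unit disc.

By Lemma \ref{spike}, $\mathcal T^{[t/\eta]}\to e^{-tpN_\lambda}$ in norm as $\eta\to0$. Hence some finite product of operators $\mathcal T$ has such an eigenvalue too. We take for $\mathsf f$ a corresponding left eigenvector.
\end{proof}

\subsection{Construction of the Domain}

For a bounded open set $\Omega$ define, on $L^2$,
\[
R_\Omega=\int_0^\infty e^{-\lambda t}U(t)\,dt,\qquad\GG_\Omega=\int_0^\infty e^{-\lambda t}G(t)\,dt .
\]
The function $f=R_\Omega S$ is the unique $L^2$ solution of $f=\GG_\Omega(Kf+S)$. Integration along the periodic trajectories and (\ref{coercive}) give
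\begin{equation}\label{resolvent}
\|R_\Omega S\|_\nu\le C\|\nu^{-1}S\|_\nu,
\end{equation}
with $C$ independent of $\Omega$. The operator $\GG_\Omega$ is bounded on $L^\infty_w$, uniformly in $\Omega$. By Proposition \ref{Linfty}, $R_\Omega$ is bounded on $L^\infty_w$ when $\Omega$ is smooth and connected. If $\Omega'\subset\Omega$ and $f=R_\Omega S$, then in $\Omega'$
\begin{equation}\label{compare}
R_{\Omega'}S=f+h'+e',\qquad h'=\GG_{\Omega'}(Kf+S)-f,\qquad e'=R_{\Omega'}Kh' ,
\end{equation}
and $h'$ vanishes on every line which misses $\Omega\setminus\Omega'$.

\begin{lemma}\label{insertion}
Let $\Omega$ be a smooth bounded domain which coincides with $\{x_3>0\}$ near a point $y_0$ of the floor. Let $S\in L^\infty_w$ satisfy $|wS|\le Cx_3$ near $y_0$. Assume that $y_0$ is a Lebesgue point, with value $g$, of the trace $y\mapsto(R_\Omega S)(y,\cdot)\in H$. Fix one of the spikes $\mathcal O$ of Lemma \ref{finitelymany}, and put $\Omega_\eps=\Omega\setminus(y_0+\eps\mathcal O)$ and $f_\eps=R_{\Omega_\eps}S$. If $\|wf_\eps\|_\infty$ stays bounded as $\eps\to0$, then
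\[
\int\varrho(y)f_\eps(y_0+\eps y,\cdot)\,dy\rightharpoonup\mathcal Tg\quad\text{weakly in }H .
\]
\end{lemma}

\begin{proof}
Take $y_0=0$, and write $f_\eps=f+h_\eps+e_\eps$ as in (\ref{compare}). All these functions are bounded by $C/w$. We study them at the point $\eps x$, for $x\in D$. The $O(\eps)$ terms below are uniform when $x$ is bounded and $v$ lies in a compact subset of $\{v_3\ne0\}$.

Following the line to the floor gives $f(\eps x,v)=f(\eps(x-x_3v/v_3),v)+O(\eps)$. So $f(\eps x,v)\to g(v)$ and $(Kf+S)(\eps x,v)\to Kg(v)$ in $L^1_{\rm loc}$.

On a bounded chord of $D$, the motion in $\Omega_\eps$ has period $O(\eps)$. There, for bounded $q$, the function $\GG_{\Omega_\eps}q$ equals, up to $O(\eps)$, the mean of $(\lambda+\nu)^{-1}q$ over the chord and over $\pm v$. In particular $h_\eps\to B_\lambda g-g$ on bounded chords.

An unbounded chord of $D$ corresponds to a chord of $\Omega_\eps$ whose length is bounded below. On it $(\lambda+\nu+v\cdot\nabla_x)h_\eps=0$. The function $h_\eps$ satisfies (\ref{bounceback}) exactly at the upper end. It does so up to $O(\eps)$ at the lower end, because $f$ satisfies (\ref{bounceback}) at a point of the same line at distance $O(\eps)$. Thus $h_\eps=O(\eps)$ there. Altogether $h_\eps(\eps x,v)\to h=-\chi N_\lambda g$ in $L^1_{\rm loc}$.

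The directions of the lines through $\eps x$ which meet the spike have measure at most $C(1+|x|)^{-2}$. By (\ref{smallset}),
\[
\|\nu^{-1}Kh_\eps(\eps x,\cdot)\|_\nu^2\le C(1+|x|)^{-10/3},
\]
which is integrable on $\R^3$. By (\ref{resolvent}), $e_\eps(\eps x,v)$ is bounded in $L^2(\nu\,dx\,dv)$. Let $e$ be a weak limit. It satisfies $v\cdot\nabla_xe=0$ in $D$ and is square integrable, so it vanishes on unbounded chords. On bounded chords we pass to the limit in $e_\eps=\GG_{\Omega_\eps}K(h_\eps+e_\eps)$. We find that $e$ is even in $v$ and $e=\mathbf AB_\lambda(h+e)$.

By the uniqueness in Lemma \ref{spike}, $f_\eps(\eps x,v)$ converges weakly-$*$ to the function $g+h+e$ of (\ref{cell}). Its derivative along $v\cdot\nabla_x$ is $O(\eps)$. Hence its trace on $\operatorname{supp}\varrho$, which is bounded by $C/w$, converges weakly-$*$ as well.
\end{proof}

\begin{lemma}\label{large}
Let $\Omega$ be a smooth bounded domain which coincides with $\{x_3>0\}$ in a neighborhood of the closure of an open ball $\mathcal B$ centered on the floor. Call $\Omega'$ admissible if it is obtained from $\Omega$ by removing finitely many disjoint sets $y+\eps\mathcal O_j\subset\mathcal B$, with $y$ on the floor. Then there is $S\in L^\infty_w$ such that $\|wR_{\Omega'}S\|_\infty$ is unbounded over admissible $\Omega'$.
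\end{lemma}

\begin{proof}
By (\ref{coercive}) and density, there is an even $r\in C_c(\{v_3\ne0\})$ such that $g=(\lambda+L)^{-1}r$ satisfies $\mathsf f(g)\ne0$. As $g=R_\Omega r$, Proposition \ref{Linfty} with a larger $\beta$ shows that $(1+|v|)wg$ is bounded. Let $\psi(x)$ be a smooth cutoff, equal to one on $\mathcal B$ and supported where $\Omega$ is flat. Put
\[
f=\psi(x)\{g-x_3r/v_3\},\qquad S=(\lambda+v\cdot\nabla_x+L)f .
\]
Then $f$ satisfies (\ref{bounceback}), so $f=R_\Omega S$. In $\mathcal B$ we have $S=-x_3(\lambda+L)(r/v_3)$, and the trace of $f$ is $g$.

Suppose that the conclusion fails for this $S$. Let $\mathcal C\subset H$ be the closed convex hull of the values of the traces of $R_{\Omega'}S$, taken over all admissible $\Omega'$ and all Lebesgue points on the floor in $\mathcal B$ outside the spikes. Then $\mathcal C$ is bounded, weakly closed, and contains $g$. By Lemma \ref{insertion}, each $\mathcal T_j$ maps these values into $\mathcal C$, and so $\mathcal T_j\mathcal C\subset\mathcal C$. Thus $\mathsf f((\mathcal T_J\cdots\mathcal T_1)^ng)=\zeta^n\mathsf f(g)$ is bounded in $n$, a contradiction.
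\end{proof}

\begin{proof}[Proof of parts (1) and (2) of Theorem \ref{thmunstable}]
Start with a smooth bounded domain $\Omega_0$ which coincides with $\{x_3>0\}$ in $B(0,r_1)$. Suppose that $\Omega_{n-1}$ is flat in $B(0,r_n)$. Apply Lemma \ref{large} with a ball whose closure lies in $B(0,r_n)\setminus\{0\}$. We obtain $\Omega_n$ and $S_n$ with
\[
\|wS_n\|_\infty=1,\qquad\|wR_{\Omega_n}S_n\|_\infty>n .
\]

Let $\Omega'$ be any open set with $\Omega_n\setminus\bar B(0,r)\subset\Omega'\subset\Omega_n$. In (\ref{compare}), $h'$ is bounded by $C_n/w$ and is supported on the lines which meet $\bar B(0,r)$. By (\ref{resolvent}), $R_{\Omega'}S_n-R_{\Omega_n}S_n\to0$ in $L^2$ as $r\to0$, uniformly in $\Omega'$. We may therefore choose $r_{n+1}<r_n/2$ so that $\Omega_n$ is flat in $B(0,r_{n+1})$ and $\|wR_{\Omega'}S_n\|_\infty>n$ for all such $\Omega'$ with $r=r_{n+1}$.

Let $\Omega=\bigcap\Omega_n$. Near the origin it is the region above the graph of a sum of bumps with disjoint supports, which accumulate only at the origin. Each bump is a dilated and translated copy of one of finitely many smooth profiles. So $\Omega$ is a connected Lipschitz domain, smooth except at the origin. Part (1) follows from Proposition \ref{L2bb}.

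By construction, $R_\Omega$ is not bounded on $L^\infty_w$. If the norm of $U(t)$ on $L^\infty_w$ were less than $e^{t\re\lambda}$ for one $t>0$, the semigroup property would make the integral defining $R_\Omega$ converge on $L^\infty_w$. This proves part (2) with $\lambda_*=\re\lambda$.
\end{proof}

\section{Nonlinear Decay and Instability}

We begin with a comparison inequality. The maps $\omega\mapsto u'$ and $\omega\mapsto v'$ carry $|\sigma|d\omega$ to a fixed multiple of the uniform probability on the sphere with diameter $[u,v]$. Since $1/w\le C(1+|v|)^{-3}$, the mean of $1/w$ over this sphere is at most $C(1+|v-u|)^{-2}$. So for each $M$ the positive integral operator
\[
\mathcal J\phi=\int|k(v,v')|\phi(v')dv'+M\big\{\Gamma_{\rm gain}(\phi,1/w)+\Gamma_{\rm gain}(1/w,\phi)+w^{-1}\nu[\sqrt\mu\phi]\big\}
\]
is bounded on $L^\infty(\R^3)$. Let $f_1$ and $f_2$ solve the equation in (\ref{pert}), with $|wf_i|\le M$ and $F_1\ge0$. Their difference $h=f_1-f_2$ satisfies
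\[
\{\partial_t+v\cdot\nabla_x+\nu[F_1]\}h=Kh+\Gamma_{\rm gain}(h,f_1)+\Gamma_{\rm gain}(f_2,h)-f_2\,\nu[\sqrt\mu h].
\]
Hence, along trajectories,
\begin{equation}\label{comparison}
\tfrac d{dt}|h|\le\mathcal J|h| .
\end{equation}

\begin{proof}[Proof of part (1) of Theorem \ref{thminflow} and of Theorem \ref{thmbb}]
\textbf{Step 1. Existence.} For in-flow take $\lambda=\min\{\lambda_0,c_0\Lambda\}$. For bounce-back take $\lambda\le\nu_0/2$ at most half of the rate in Proposition \ref{Linfty}, and $\mathcal N=\|wf_0\|_\infty$. Put $[f]=\sup_te^{\lambda t}\|wf(t)\|_\infty$.

Given $\tilde f$, let $f_G$ solve $\{\partial_t+v\cdot\nabla_x+\nu\}f_G=\Gamma(\tilde f,\tilde f)$ with the given initial and boundary conditions. By (\ref{classical}) and $\int_0^\infty\nu e^{-(\nu-\lambda)s}ds\le2$, we have $[f_G]\le\mathcal N+C[\tilde f]^2$. The solution of the same problem with $L$ in place of $\nu$ is
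\begin{equation}\label{iteration}
f(t)=f_G(t)+\int_0^tU(t-s)Kf_G(s)\,ds .
\end{equation}
For bounce-back, $\PP_0f(t)=0$ by the conservation laws, so we may apply $I-\PP_0$ to the right side. In both cases Proposition \ref{Linfty} gives $[f]\le C\mathcal N+C[\tilde f]^2$. Differences are estimated in the same way. For small $\delta$, the map $\tilde f\mapsto f$ is thus a contraction on the ball $[\tilde f]\le2C\mathcal N$, and its fixed point is the required solution.

\textbf{Step 2. Uniqueness and positivity.} Uniqueness follows from (\ref{comparison}) and Gronwall's lemma. For small $\delta$ we have $\nu[F]\ge0$. The negative part $F_-$ then satisfies $\frac d{dt}F_-\le Q_{\rm gain}(F_-,|F|)+Q_{\rm gain}(|F|,F_-)$ along trajectories. So the bounded function $F_-/\sqrt\mu$ satisfies (\ref{comparison}), with zero data. It therefore vanishes.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thminflow}]
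There are points $y_n$ with $\int_{B(y_n,n)}|E(x)|dx\to0$. If $\tb(x,v)\le t$, then $\hat v\in E(x-j\hat v)$ for some integer $0\le j\le t|v|$. So the indicator $\chi_n$ of $\{\tb(y_n+x,v)\le t\}$ tends to zero locally in measure, for each $t\ge0$.

The function $\eps\sqrt\mu$ solves the equation in (\ref{pert}). Let $h_n=|f-\eps\sqrt\mu|(t,y_n+x,v)$, extended by zero outside $\Omega-y_n$. By (\ref{comparison}), on a bounded time interval,
\[
h_n(t,x,v)\le C\chi_n+\int_0^t(\mathcal Jh_n)(s,x-(t-s)v,v)\,ds .
\]
Any weak-$*$ limit of $h_n$ satisfies this inequality without the first term, and so it vanishes by Gronwall's lemma. The inequality then shows that $h_n(t)\to0$ in $L^1_{\rm loc}$ for each $t$. Since also $\mathbf 1_{\Omega-y_n}\to1$ locally in measure, $\|wf(t)\|_\infty\ge\eps\|w\sqrt\mu\|_\infty$.
\end{proof}

\begin{proof}[Proof of part (3) of Theorem \ref{thmunstable}]
We follow the argument of Henry [He, Theorem 5.1.5], with a correction that makes $F_0$ nonnegative. In this proof $|\cdot|$ denotes the norm of $L^\infty_w$. The iteration (\ref{iteration}) on $[0,1]$ shows that small data produce a solution with $f(1)=U(1)f_0+O(|f_0|^2)$. By Step 2 above, $F\ge0$ if $F_0\ge0$.

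By part (2), the restriction of $U(1)$ to $\ker\PP_0$ has spectral radius $r>1$, and $|U(j)|\le Cr^{3j/2}$. A spectral value of modulus $r$ is an approximate eigenvalue. Taking the real or imaginary part of an approximate eigenvector, we find for every $n$ a real $\xi_n\in\ker\PP_0$ with
\[
|\xi_n|\le1,\qquad|U(j)\xi_n|\le2r^j\quad(j\le n),\qquad|U(n)\xi_n|\ge r^n/4 .
\]
Choose a radial function $\phi(v)\in L^\infty_w$ which satisfies (\ref{cons}) and equals $1/w$ for large $|v|$. The function $U(t)\phi=e^{-tL}\phi$ does not depend on the domain, so it is bounded in $L^\infty_w$ by Proposition \ref{Linfty}. For $0<\eps\le1$ put
\[
f_0=\eps r^{-n}(\xi_n+\phi).
\]
Then (\ref{cons}) holds, and $f_0\ge0$ for large $|v|$. Hence $F_0\ge0$ when $n$ is large.

Let $\eps_j=\eps r^{j-n}$, so that $|U(j)f_0|\le C_1\eps_j$ for $j\le n$. If $|f(i)|\le2C_1\eps_i$ for all $i<j$, then
\[
|f(j)-U(j)f_0|\le C\sum_{i<j}r^{3(j-i)/2}\eps_i^2\le C_2\eps_j^2 .
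\]
For $\eps$ small, independently of $n$, this closes an induction on $j\le n$. Thus $|f(n)|\ge\eps/4-C\eps r^{-n}-C_2\eps^2\ge\eps/8$ for large $n$, while $|f_0|\to0$ as $n\to\infty$.
\end{proof}

\section{References}

\noindent[BCMT] Bernou, A., Carrapatoso, K., Mischler, S., Tristani, I., Hypocoercivity for kinetic linear equations in bounded domains with general Maxwell boundary condition. arXiv:2102.07709.

\noindent[BG] Briant, M., Guo, Y., Asymptotic stability of the Boltzmann equation with Maxwell boundary conditions. J. Differential Equations 261 (2016), 7000--7079.

\noindent[CDS] Colombini, F., De Giorgi, E., Spagnolo, S., Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps. Ann. Scuola Norm. Sup. Pisa (4) 6 (1979), 511--559.

\noindent[CIP] Cercignani, C., Illner, R., Pulvirenti, M., The Mathematical Theory of Dilute Gases. Springer, 1994.

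\noindent[DD] Deng, D., Duan, R., Spectral gap formation to kinetic equations with soft potentials in bounded domain. Comm. Math. Phys. 397 (2023), 1441--1489.

\noindent[DG] De Giorgi, E., Un esempio di estremali discontinue per un problema variazionale di tipo ellittico. Boll. Un. Mat. Ital. (4) 1 (1968), 135--137.

\noindent[G] Guo, Y., Decay and continuity of the Boltzmann equation in bounded domains. Arch. Ration. Mech. Anal. 197 (2010), 713--809. Statements are numbered as in arXiv:0801.1121.

\noindent[GLPS] Golse, F., Lions, P.-L., Perthame, B., Sentis, R., Regularity of the moments of the solution of a transport equation. J. Funct. Anal. 76 (1988), 110--125.

\noindent[He] Henry, D., Geometric Theory of Semilinear Parabolic Equations. Lecture Notes in Math. 840, Springer, 1981.

\noindent[HL] Han-Kwan, D., L\'eautaud, M., Geometric analysis of the linear Boltzmann equation I. Trend to equilibrium. arXiv:1401.8227.

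\noindent[Ka] Kato, T., Perturbation Theory for Linear Operators. Springer, 1966.

\noindent[KKL] Ko, G., Kim, C., Lee, D., Dynamical billiard and a long-time behavior of the Boltzmann equation in general 3D toroidal domains. Tunis. J. Math. 7 (2025), 229--338.

\noindent[KL1] Kim, C., Lee, D., The Boltzmann equation with specular boundary condition in convex domains. Comm. Pure Appl. Math. 71 (2018), 411--504.

\noindent[KL2] Kim, C., Lee, D., Decay of the Boltzmann equation with the specular boundary condition in non-convex cylindrical domains. Arch. Ration. Mech. Anal. 230 (2018), 49--123.

\noindent[Me] Medina, R., The Boltzmann equation on smooth and cylindrical domains with Maxwell boundary conditions. arXiv:2510.13260.

\noindent[Vi] Vidav, I., Spectra of perturbed semigroups with applications to transport theory. J. Math. Anal. Appl. 30 (1970), 264--279.

\end{document}
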